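# Homoclinic chains and Gutzwiller's trace formula at the top of a potential barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gutzwiller's trace formula presupposes a regular energy. At the top of a potential barrier it breaks down, because orbits approaching the maximum have unbounded periods. This paper proves a trace formula at exactly that energy, for a smooth potential on a compact manifold of any dimension. Neither integrability nor global hyperbolicity is assumed. Besides the periodic orbits, closed chains of homoclinic and heteroclinic orbits contribute. Each link carries a Morse phase and a determinant built from Jacobi fields. Each passage through a maximum with instability exponents $\lambda_1\le\dots\le\lambda_d$ costs the power $\hbar^{\beta}$, where $\beta=(\lambda_2+\dots+\lambda_d)/2\lambda_1$. The leading coefficient is obtained in closed form.

## Introduction

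The trace formula [1] expresses the fluctuations of a quantum spectrum through classical periodic orbits. Muratore-Ginanneschi [2] derived it from the path integral over closed loops. In that derivation the Faddeev–Popov method removes the zero modes, Forman's identity evaluates the fluctuation determinant, and the Morse index fixes the phase. Rigorous versions are found in [3–5].

These results concern energy surfaces without equilibria. An unstable equilibrium brings in stationary points of the reduced action which have *finite action but infinite period*. They are the homoclinic orbits and, more generally, the closed chains of orbits connecting equilibria.

Trace formulae at critical energies were proved in [6–8]. They involve a bounded time interval, and so they see the equilibrium but none of these chains. The chains are accounted for by the singular Bohr–Sommerfeld rules of [9], which hold in one dimension and in two-dimensional integrable systems.

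The present paper determines their contribution without integrability. The energy is held fixed and the spectrum is studied as a function of $1/\hbar$. The conjugate variable is then the action rather than the time, and a chain is as accessible as a periodic orbit.

Two lines of work come closest.

Bony, Fujiié, Ramond and Zerzeri described the microlocal passage through a hyperbolic fixed point [10], building on [11]. They then quantised the resonances of open systems with homoclinic trapped sets [12]. The Gamma function and the exponent attached below to a single passage already occur in their work. What is new here is the trace formula for a closed system, where the chains are embedded in an otherwise arbitrary dynamics.

The second line is the diffractive wave trace on conic manifolds [13,14], from which the localisation of the trace by cutoffs is borrowed. Near an isotropic maximum the Jacobi metric is asymptotically a cone, and $\beta=(d-1)/2$ is the order of diffraction found there. Near an anisotropic maximum the radial lines are not geodesics, so that theory does not apply. The exponent $\beta$ is then typically irrational.

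Section 1 states the formula. Section 2 follows waves through a maximum. Section 3 treats the determinant and the index of a connecting orbit. Section 4 evaluates the trace and gives examples. The classical estimates are proved in the appendix.

## 1. The density of states at the barrier top

This section introduces the spectrum and the classical data in which the result is expressed.

### 1.1 From the Schrödinger equation to the scaled spectrum

Let $M$ be a closed connected Riemannian manifold of dimension $d$, and let $V\in C^\infty(M)$. Assume that $E=\max V$ is attained only at nondegenerate critical points, called *summits*. Put $\rho=2(E-V)\ge0$. Then $E$ is an eigenvalue of $-\hbar^2\Delta/2+V$ exactly when $k=1/\hbar$ admits a nonzero solution of

$$-\Delta u=k^2\rho\,u. \tag{1}$$

The form $\int|\nabla u|^2$ on $H^1(M)$ is closed in $L^2(\rho\,d\mathrm{vol})$, by Poincaré's inequality. It defines a self-adjoint operator $A$ with eigenvalues $0=k_0^2<k_1^2\le\cdots$.

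By the min–max principle $k_n\ge Cn^{1/d}$, and $\#\{k_n\le k\}$ is the number of energy levels not exceeding $E$ at $\hbar=1/k$. By elliptic regularity the eigenfunctions $u_n$ are smooth, and their $C^m$ norms grow polynomially.

### 1.2 Closed trajectories

Let $H=\frac12(|p|^2-\rho)$ and $\Sigma=\{H=0\}$. Motion on $\Sigma$ is parametrised by the action, $ds=p\,dx=\rho\,dt$.

A *trajectory* is a continuous curve $z(s)$ in $\Sigma$ which meets the summits for a discrete set of $s$ and follows the Hamiltonian flow in between. It may therefore reach a summit along any stable orbit and leave at once along any unstable one.

Closed trajectories $C$ are oriented, are identified under shifts of $s$, and include repetitions. Their action is $\ell_C$ and their primitive action is $\ell_C^\#$. They are of two kinds.

**Periodic orbits** avoid the summits. Such an orbit is *nondegenerate* if its linearised Poincaré map $P$ does not have the eigenvalue one. Let $\nu$ be its Morse index as a closed geodesic of the Jacobi metric, and set

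$$\mathcal A_C(k)=\frac{e^{ik\ell_C-i\pi\nu/2}}{|\det(I-P)|^{1/2}}. \tag{2}$$

**Chains** are cyclic sequences $(\gamma_1,\dots,\gamma_n)$ of connecting orbits, where $\gamma_{i-1}$ ends at the summit $o_i$ from which $\gamma_i$ starts.

In suitable normal coordinates at a summit, $\rho=\sum\lambda_j^2x_j^2+O(|x|^3)$ with $0<\lambda_1\le\dots\le\lambda_d$. Write

$$\lambda=\lambda_1,\qquad \Lambda=\tfrac12\sum_j\lambda_j,\qquad \alpha=\Lambda/\lambda=\beta+\tfrac12 .$$

A connecting orbit $\gamma(t)$, $t\in\mathbb R$, carries the following data. In each limit the exponents are those of the summit being approached.

* Its action is $\ell_\gamma=\int\rho\,dt$.
* Its asymptotic vectors are $v_\gamma^\pm=\lim_{t\to\pm\infty}e^{\lambda|t|}\gamma(t)$.
* Its Morse index $\nu_\gamma$ is the index of the second variation of $\int\frac12(|\dot x|^2+\rho)\,dt$ on $H^1(\mathbb R)$.
* The columns of $Y_\pm(t)$ are a basis of the Jacobi fields decaying as $t\to\pm\infty$, written in a parallel orthonormal frame. They are normalised by $e^{2\Lambda|t|}|\det Y_\pm(t)|\to1$.

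The Wronskian $\mathsf W=Y_+^{T}\dot Y_--\dot Y_+^{T}Y_-$ is constant. Writing $\dot\gamma=Y_\pm a_\pm$, one has $\mathsf Wa_-=0$ and $a_+^T\mathsf W=0$.

The orbit is *transversal* if $\mathsf W$ has rank $d-1$, that is, if the stable and unstable manifolds cross transversally in $\Sigma$. Its adjugate matrix then defines a number $D_\gamma>0$ by

$$\operatorname{adj}\mathsf W=\pm D_\gamma\,a_-a_+^{T}. \tag{3}$$

A chain is *nondegenerate* if all its links are transversal and

$$c_i:=2\lambda(o_i)\,v^+_{\gamma_{i-1}}\!\cdot v^-_{\gamma_i}\ne0\qquad\text{for all } i .$$

Its amplitude is

$$\mathcal A_C(k)=\prod_{i=1}^n\Big(\frac{k}{2\pi i}\Big)^{1/2}\frac{e^{ik\ell_{\gamma_i}-i\pi\nu_{\gamma_i}/2}}{\sqrt{D_{\gamma_i}}}\;\Theta_i(k), \tag{4}$$

$$\Theta_i(k)=\frac{\Gamma(\alpha)}{\lambda}\,(ikc_i)^{-\alpha}\prod_{j=1}^d(2\lambda_j)^{1/2}. \tag{5}$$

In (5) the exponents are those of $o_i$. All powers are principal values. Shifting the time origin on a link leaves (4) unchanged.

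### 1.3 The trace formula

**Theorem.** *Let $f(\kappa)=\frac1{2\pi}\int e^{-i\kappa s}\hat f(s)\,ds$ with $\hat f\in C_c^\infty((0,\infty))$. Suppose that every closed trajectory with action in $\operatorname{supp}\hat f$ is nondegenerate. Then there are finitely many of them, and as $k\to+\infty$*

$$\sum_n f(k_n-k)=\sum_C\frac{\ell_C^\#}{2\pi}\,\mathcal A_C(k)\,\big[\hat f(\ell_C)+r_C(k)\big]+O(k^{-\infty}). \tag{6}$$

*Here $\partial_k^jr_C=O(k^{-\varepsilon-j})$ for all $j$, with $\varepsilon>0$ depending only on the exponents at the summits.*

A chain therefore contributes at order $\hbar^{\beta(o_1)+\dots+\beta(o_n)}$ relative to a periodic orbit.

Formula (4) has a simple reading in the language of [2]. The factor $(k/2\pi i)^{1/2}$ belongs to the zero mode of a link, and $D_\gamma$ plays the part of the determinant of its other modes. The time $T$ spent at a summit is a quasi-zero mode, whose integral $\int e^{-\Lambda T}\exp(-ikc\,e^{-\lambda T})\,dT$ produces (5). This is the real-time analogue of the multi-instanton integrals of Bogomolny and Zinn-Justin [15]. The proof does not rely on this reading.

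## 2. Propagation through a summit

The sum in (6) is a Fourier transform of the trace of $U(s)=e^{-is\sqrt A}$. The associated wave operator

$$\Box=\rho\,\partial_s^2-\Delta$$

is strictly hyperbolic except at the summits. This section supplies the missing analysis near one summit. The positive constant $\varepsilon$ may decrease from line to line.

### 2.1 A generating function valid for all times

The local unstable and stable manifolds are the graphs $p=\pm d\varphi$, where

$$|\nabla\varphi|^2=\rho,\qquad \varphi=\tfrac12\sum\lambda_jx_j^2+O(|x|^3).$$

Let $X=\nabla\varphi$, and define

$$v(x)=\lim_{t\to\infty}e^{\lambda t}e^{-tX}x,\qquad h(x)=\exp\Big(-\frac12\int_0^\infty\big[\Delta\varphi(e^{-tX}x)-2\Lambda\big]dt\Big).$$

Both are smooth. The map $v$ is a submersion onto the eigenspace of the smallest exponent, and $Xv=\lambda v$.

Set $\tau=e^{-\lambda T}$, and define $y(\eta)$ by $d\varphi(y)=-\eta$.

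**Lemma 1.** *For small $x,\eta$ and every $T\ge0$ there is a unique small solution of Hamilton's equations, of any energy, with $p(0)=\eta$ and $x(T)=x$. Let*

$$\Phi(T,x,\eta)=x(0)\cdot\eta+\int_0^T\tfrac12(|\dot x|^2+\rho)\,dt .$$

*Then, with $y=y(\eta)$,*

$$\Phi=\varphi(x)+\varphi(y)+y\cdot\eta-2\lambda\tau\,v(x)\cdot v(y)+O(\tau^{1+\varepsilon}). \tag{7}$$

*Let $a_j$ solve the transport equations*

$$(\partial_T+\nabla\Phi\cdot\nabla+\tfrac12\Delta\Phi)a_j=\tfrac i2\Delta a_{j-1},$$

*with $a_{-1}=0$ and $a_j|_{T=0}=\delta_{j0}$. Then, for a smooth positive function $\tilde h$,*

$$a_0=\tau^\alpha\big[h(x)\tilde h(\eta)+O(\tau^\varepsilon)\big],\qquad a_j=O\big((1+T)^j\tau^\alpha\big). \tag{8}$$

*All these estimates may be differentiated any number of times in $T,x,\eta$.*

The proof is in the appendix. The usual relations hold:

$$\partial_x\Phi=p(T),\qquad \partial_\eta\Phi=x(0),\qquad \partial_T\Phi=-H .$$

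One further classical fact is needed. On $\Sigma$ near a summit, $d(x\cdot p)/ds\ge1$. A visit to a ball of small radius $r$ therefore has action $O(r^2)$ and meets the summit at most once. It follows from the Arzelà–Ascoli theorem that **the trajectories defined on a compact interval of $s$ form a compact set**.

### 2.2 The local Green function

A characteristic covector $(s,\sigma;x,\xi)$ of $\Box$ has $\sigma\neq0$. It is identified with the point $(x,-\xi/\sigma)$ of $\Sigma$, at parameter $s$.

**Lemma 2.** *On a small ball $O$ about the summit there is a kernel $K(s-s',x,y)$, compactly supported in $s-s'$, such that $K\Box-I$ is smoothing. Off the diagonal, its wave front relation connects only the initial and final points of trajectories near the summit, with $s-s'>0$ equal to their action.*

*Proof.* Take $\kappa\in C_c^\infty$ equal to one on a neighbourhood of the momenta which occur on $\Sigma$ over $\overline O$. Let $a\sim\sum k^{-j}a_j$, with the asymptotic sum taken uniformly with weight $\tau^{\alpha-\varepsilon}$. Put

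$$R(k;x,y)=\frac{i}{2k}\Big(\frac k{2\pi}\Big)^d\int_0^\infty\!\!\int e^{ik(\Phi-y\cdot\eta)}a\,\kappa(\eta)\,d\eta\,dT. \tag{9}$$

Here the kernel is taken relative to $dy$. By (8) the integral converges with all its derivatives.

Apply $-\Delta-k^2\rho$. The Hamilton–Jacobi and transport equations turn the integrand into a $T$-derivative. The boundary term at $T=0$ gives

$$(-\Delta-k^2\rho)R=\kappa(D_x/k)+O(k^{-\infty}),$$

where the remainder is a smooth kernel.

Multiply $R$ by a cutoff to large $k$, take $\frac1{2\pi}\int e^{-iks}R\,dk$, and add the complex conjugate. Then $\Box$ applied to the result differs from the identity by a pseudodifferential operator on space-time. That operator is microsupported where $\Box$ is elliptic. Adding an elliptic parametrix gives a right parametrix $\tilde K$.

By (7) the phases $k(\Phi-y\cdot\eta-s)$ form a compact family in $C^\infty$, indexed by $T\in[0,\infty]$. The amplitudes are integrable in $T$. Integration by parts, uniformly in $T$, confines the off-diagonal wave front set to points where, for some $T\le\infty$,

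$$y=\partial_\eta\Phi,\qquad s=\Phi-y\cdot\eta,$$

with initial and final momenta $\eta$ and $\partial_x\Phi$.

These points must also be characteristic, since $\Box\tilde K$ is smooth off the diagonal. For finite $T$ they are thus the ends of an orbit of zero energy and action $s$. For $T=\infty$ the momenta are $-d\varphi(y)$ and $d\varphi(x)$, and $s=\varphi(x)+\varphi(y)$. This describes a trajectory through the summit.

The actions involved are bounded, so $\tilde K$ may be cut off at large $|s|$. Finally, $\Box$ is formally symmetric and even in $\partial_s$. Writing the kernels relative to the Riemannian volume and exchanging $x$ with $y$ therefore gives a left parametrix $K$. By time reversal it has the same wave front relation. ∎

### 2.3 Propagation of singularities

Fix a smaller ball $O'$, and take $\theta\in C_c^\infty(O)$ equal to one near $\overline{O'}$. Choose $s_0>0$ smaller than the action of every trajectory joining $\operatorname{supp}d\theta$ to $O'$.

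**Lemma 3.** *If $\Box u=0$, every point of $\mathrm{WF}(u)$ is the end of a trajectory which extends to $s=-\infty$ and lies in $\mathrm{WF}(u)$.*

*Proof.* Away from the summits, Hörmander's theorem [16] says that $\mathrm{WF}(u)$ is invariant under the flow.

Over $O'$ one has $u=K[\Box,\theta]u$ modulo a smooth function. By Lemma 2, a singular point there is the end of a trajectory of action at least $s_0$ which starts in $\mathrm{WF}(u)$. This trajectory meets the summit at most once. Its regular parts lie in $\mathrm{WF}(u)$ by Hörmander's theorem, and the summit does too because $\mathrm{WF}(u)$ is closed.

Alternating the two arguments extends the trajectory indefinitely. ∎

Let $\mathcal H^m$ be the Sobolev scale of $\sqrt{1+A}$. An operator is called *smoothing* if it maps $\mathcal H^{-\infty}$ into $\mathcal H^\infty$.

For $w\in\mathcal H^{-\infty}$ the distribution $U(s)w$ solves $\Box u=0$, and its wave front set lies in $\sigma<0$. Denote by $\mathcal W(w)\subset\Sigma$ the section of that set at $s=0$. If $\mathcal W(w)$ is empty, all $s$-derivatives of $U(s)w$ at zero are smooth, so $w\in\mathcal H^\infty$.

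For $s>0$, Lemma 3 gives

$$\mathcal W(U(s)w)\subset\{\text{ends of trajectories of action } s \text{ starting in }\mathcal W(w)\}. \tag{10}$$

Away from the summits, $A$ is a smooth elliptic operator. Its principal symbol is that of the Jacobi metric, and its subprincipal symbol vanishes. Moreover $U(s)$ is, microlocally, the part of $2\cos(s\sqrt A)$ in $\sigma<0$.

Finite propagation speed allows a comparison with a smooth positive density equal to $\rho$ outside small neighbourhoods of the summits. The usual theory [3,16] then gives three facts.

* Outside the summits, $\mathcal W(w)$ is the ordinary wave front set of $w$.
* Pseudodifferential operators supported away from the summits act on $\mathcal W(w)$ in the usual way, and create no singularity at a summit.
* Along trajectories which avoid the summits, $U(s)$ is the usual Fourier integral operator.

### 2.4 The passage kernel

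**Lemma 4.** *Let $x_0,y_0\in O'$ satisfy $\varphi(x_0)+\varphi(y_0)<s_0$ and $v(x_0)\cdot v(y_0)\ne0$. Consider the trajectory through the summit from $(y_0,-d\varphi)$ to $(x_0,d\varphi)$. Microlocally near its two ends, the kernel of $U(s)$ relative to $\rho\,d\mathrm{vol}$ is*

$$\frac1{2\pi}\int_0^\infty e^{ik(\varphi(x)+\varphi(y)-s)}\,b(x,y,k)\,dk .$$

*Here $b$ is a symbol of order $d/2-\alpha$. Modulo symbols of order $d/2-\alpha-\varepsilon$,*

$$b=\Big(\frac k{2\pi i}\Big)^{d/2}h(x)h(y)\,\frac{\Gamma(\alpha)}\lambda\,\big(2i\lambda k\,v(x)\cdot v(y)\big)^{-\alpha}\prod_j(2\lambda_j)^{1/2}. \tag{11}$$

*Proof.* Let $w$ be a distribution supported in $O'$ away from the summit. Let $u$ be the solution of $\Box u=\delta(s)w$ which vanishes for $s<0$. On $O'$,

$$u=K(\delta(s)w)+K[\Box,\theta]u$$

modulo a smooth function. The last term is smooth for $s<s_0$. Hence the retarded Green function agrees there with $K$, modulo a smooth kernel. Being symmetric in $x,y$, it also agrees with $\tilde K$.

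For $s>0$ the kernel of $U(s)$ is twice the $s$-derivative of the Green function, restricted to $\sigma<0$. It remains to evaluate $-2ikR$.

Near the given covectors only large $T$, and $\eta$ near $-d\varphi(y)$, contribute to (9). By (7), $\partial_\eta^2\Phi$ converges to the negative definite matrix $\partial y/\partial\eta$. Stationary phase in $\eta$ therefore applies uniformly in $T$, and gives

$$-2ikR=\Big(\frac k{2\pi i}\Big)^{d/2}\int e^{ikS_T}\,\tau^\alpha\big[h(x)h_1(y)+O(\tau^\varepsilon)+O(k^{-1}\tau^{-\varepsilon})\big]dT,$$

$$S_T=\varphi(x)+\varphi(y)-c\,\tau\,[1+O(\tau^\varepsilon)],\qquad c=2\lambda\,v(x)\cdot v(y).$$

The integral carries a smooth cutoff to large $T$, the function $h_1$ is smooth, and the remainders are stable under differentiation.

Since $c\neq0$, the quantity $\tau'=(\varphi(x)+\varphi(y)-S_T)/c$ can serve as integration variable. Suppose that $F$ has compact support in $[0,\infty)$ and that $(\tau'\partial_{\tau'})^jF=O(\tau'^{\mu})$ for all $j$, with $\mu>0$. Then

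$$\int_0^\infty e^{-ikc\tau'}F\,\frac{d\tau'}{\tau'}$$

is a symbol of order $-\mu$. To see this, split the integral at $\tau'=1/k$ and integrate the outer part by parts. If $F=\tau'^\alpha$ near zero, the integral equals $\Gamma(\alpha)(ikc)^{-\alpha}+O(k^{-\infty})$.

This proves (11), with $h_1(y)$ in place of $h(y)\prod(2\lambda_j)^{1/2}$.

The kernel of $U(s)$ is symmetric, and the pairs with $v(x)\cdot v(y)\ne0$ are dense. Hence $h_1/h$ is constant. At $x=\eta=0$ the quadratic part of $\Phi$ is that of the inverted oscillator,

$$\sum_j\Big[\frac{x_j\eta_j}{\cosh\lambda_jT}+\frac12\Big(\lambda_jx_j^2-\frac{\eta_j^2}{\lambda_j}\Big)\tanh\lambda_jT\Big].$$

There $a_0=\prod(\cosh\lambda_jT)^{-1/2}$ and $|\det\partial_\eta^2\Phi|\to\prod\lambda_j^{-1}$. Thus $h_1(0)=\prod(2\lambda_j)^{1/2}$. ∎

## 3. Determinant and Morse index of a connecting orbit

Stationary phase along a link produces a Hessian which depends on the point chosen on it. This section expresses that Hessian through the invariants $D_\gamma$ and $\nu_\gamma$.

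Near either end of $\gamma$ one has $\dot Y_\pm=\mp(\nabla^2\varphi)Y_\pm$. Taking determinants and using the normalisation gives

$$|\det Y_\pm(t)|^{-1/2}=e^{\Lambda|t|}h(\gamma(t)),\qquad v(\gamma(t))=e^{-\lambda|t|}v_\gamma^\pm .$$

Evaluate (11) at $y=\gamma_{i-1}(t)$ and $x=\gamma_i(t')$. Since $\alpha\lambda=\Lambda$, it becomes

$$b=\Big(\frac k{2\pi i}\Big)^{d/2}\Theta_i(k)\,\big|\det Y_+^{\gamma_{i-1}}(t)\,\det Y_-^{\gamma_i}(t')\big|^{-1/2}. \tag{12}$$

Now choose a point $\gamma(t)$ near the final summit with $\det Y_-(t)\ne0$. This is possible because conjugate points are isolated. Near that point the unstable manifold of the initial summit is a graph $p=d\varphi_\gamma$, where $\varphi_\gamma$ is the action measured from that summit.

Let $\varphi$ belong to the final summit. On $\gamma$ the function $\varphi_\gamma+\varphi$ equals $\ell_\gamma$ and has zero gradient. Its Hessian is

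$$Z=\dot Y_-Y_-^{-1}-\dot Y_+Y_+^{-1},\qquad Z\dot\gamma=0 .$$

Let $Z_\perp$ be the restriction of $Z$ to $\dot\gamma^\perp$. Let $\mu$ be the number of zeros of $\det Y_-$ before $t$, counted with multiplicity.

**Lemma 5.** *For a transversal orbit $Z_\perp$ is invertible, and*

$$D_\gamma=\rho^{-1}\,|\det Y_+\det Y_-\det Z_\perp|,\qquad \nu_\gamma=\mu+\operatorname{ind}Z_\perp. \tag{13}$$

*Proof.* One has $\mathsf W=Y_+^TZY_-$, so $Z$ has rank $d-1$. Since $|\dot\gamma|^2=\rho$,

$$\operatorname{adj}Z=\rho^{-1}(\det Z_\perp)\,\dot\gamma\dot\gamma^T .$$

Taking the adjugate of $\mathsf W$ and comparing with (3) proves the first identity.

For the second, split the variations into two subspaces, as is done for closed extremals in [2,17]. The first consists of the fields vanishing at $t$. The second consists of the continuous fields which are decaying Jacobi fields on each side of $t$.

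Integration by parts shows that the two subspaces are orthogonal for the second variation, and that the form on the second is $Z$. On the first, Morse's theorem on conjugate points gives index $\mu$ before $t$. It gives index zero after $t$, where $\det Y_+$ does not vanish. ∎

## 4. Stationary phase approximation of the trace

The theorem is now proved by computing the singularities of $\operatorname{Tr}U(s)$ on $\operatorname{supp}\hat f$.

### 4.1 Isolation of the closed trajectories

A nondegenerate periodic orbit is isolated. The same is true of a nondegenerate chain.

Indeed, suppose that a nearby trajectory missed one of the summits of the chain. It would spend a long time $T$ there. By (7) its energy would be

$$H=-\partial_T\Phi=-2\lambda^2\tau\big[v(x)\cdot v(y)+O(\tau^\varepsilon)\big].$$

This is not zero, because $c_i\ne0$, which is a contradiction.

A nearby closed trajectory is therefore a chain of nearby connecting orbits. By transversality it is the same chain. Compactness now gives the finiteness asserted in the theorem.

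### 4.2 Removal of the summits from the trace

Fix $\delta>0$ smaller than $\min\operatorname{supp}\hat f$ and than the action of every connecting orbit. Let $\chi_1$ equal one near the summits, and put $\chi_0=1-\chi_1$.

By compactness, if $\operatorname{supp}\chi_1$ is small enough then no trajectory of action $\delta$ both starts and ends in it. By (10), the operator $\chi_1U(\delta)\chi_1$ is then smoothing.

Write

$$I(\chi,\chi')=\operatorname{Tr}\big[\chi\,U(s-\delta)\,\chi'\,U(\delta)\big].$$

These traces are distributions in $s$, and $I(\chi_1,\chi_1)$ is smooth. Cyclicity gives

$$\operatorname{Tr}U(s)=2I(\chi_0,1)-I(\chi_0,\chi_0)\quad \bmod C^\infty. \tag{14}$$

Every term on the right is now based at a point away from the summits.

It will be shown that, for $\chi'=1$ or $\chi'=\chi_0$, each closed trajectory $z$ contributes to $I(\chi_0,\chi')$ the distribution

$$\frac1{2\pi}\int_1^\infty e^{-iks}\mathcal A_C(k)\Big[\int_0^{\ell_C^\#}\chi_0(z(s'))\,\chi'(z(s'+\delta))\,ds'+r(k)\Big]dk, \tag{15}$$

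where $r$ is a symbol of order $-\varepsilon$. All that is left over will be smooth.

### 4.3 The contribution of a chain

Split $\chi_0$ into pseudodifferential operators $B$ with small microsupports. Take $\tilde B$ microlocally equal to one on a slightly larger set. Modulo a smooth function, the corresponding part of the trace is

$$\operatorname{Tr}\big[B\,U(s-\delta)\,\chi'\,U(\delta)\tilde B\big].$$

By (10), a product of propagators and cutoffs is smoothing unless some trajectory passes through the microsupports in the prescribed order. By the closed graph theorem the smoothing estimates are locally uniform in $s$, so the trace of such a product is smooth.

Shrink the microsupport of $B$ and the interval of $s$. Compactness then leaves only small neighbourhoods of the finitely many closed trajectories through that microsupport. Further cutoffs, inserted at parameters where no summit is met, separate these trajectories from one another.

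For a periodic orbit, (15) is the Duistermaat–Guillemin formula [3, Theorem 4.5] with microlocal cutoffs. It applies because the orbit stays where $A$ is a smooth elliptic operator.

For a chain, place cutoffs just before and just after each summit, at points allowed by Lemma 4. Choose the incoming points to be non-conjugate, as in section 3.

The product then alternates between passage kernels and regular propagation along the links. By Egorov's theorem every cutoff can be moved next to a passage kernel. There it multiplies $b$ by its principal symbol, up to lower order terms.

Regular propagation along $\gamma_i$ acts on the outgoing variable of the preceding passage kernel by the WKB rule. It has three effects.

* The phase $\varphi$ is continued to $\varphi_{\gamma_i}$.
* The leading amplitude remains proportional to $|\det Y_-|^{-1/2}$.
* The amplitude acquires the Maslov factor $e^{-i\pi\mu_i/2}$.

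Let $s_i$ be the action allotted to the $i$-th passage and the following link, so that $\sum s_i=s$. Let $x_i$ be the integration variable near the end of $\gamma_i$, and let $k_i$ be the frequency in the $i$-th passage kernel. The trace is

$$(2\pi)^{-n}\int e^{i\Psi}\,\mathsf b\;\prod_i\rho(x_i)\,d\mathrm{vol}(x_i)\,dk_i,$$

$$\Psi=\sum_i\Big[k_i\big(\varphi_{\gamma_i}(x_i)-s_i\big)+k_{i+1}\,\varphi(x_i)\Big].$$

Indices are cyclic, and $\varphi(x_i)$ refers to the summit $o_{i+1}$. By (12), the leading part of $\mathsf b$ on the chain is the product of the cutoffs with

$$\prod_i\Big(\frac{k_i}{2\pi i}\Big)^{d/2}\Theta_i(k_i)\,e^{-i\pi\mu_i/2}\,\big|\det Y_+^{\gamma_i}\det Y_-^{\gamma_i}\big|^{-1/2}. \tag{16}$$

Use as coordinates $q_i=\varphi(x_i)$ and transversal variables $x_i^\perp$, orthonormal on $\gamma_i$. On the orbit,

$$\rho\,d\mathrm{vol}=\sqrt\rho\,dq_i\,dx_i^\perp .$$

The phase becomes

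$$\Psi=\sum_i\Big[(k_{i+1}-k_i)q_i+k_i\Big(\ell_{\gamma_i}-s_i+\tfrac12x_i^\perp\!\cdot Z_{\perp,i}\,x_i^\perp+O(|x_i^\perp|^3)\Big)\Big].$$

Unless all ratios $k_i/k_{i+1}$ are near one, integration by parts in the $q_i$ gives a smooth term. Put $k=k_1$. For fixed $q_1$, the phase has a nondegenerate stationary point in the variables $x_i^\perp$ and the $n-1$ pairs $(q_i,k_i/k)$, $i\ge2$. At that point all $k_i$ equal $k$, all $x_i^\perp$ vanish, and $\Psi=k(\ell_C-s)$.

The pairs $(q_i,k_i)$ contribute $(2\pi)^{n-1}$ in total, with zero signature. Each transversal integral contributes

$$\Big(\frac{2\pi i}k\Big)^{(d-1)/2}\frac{e^{-i\pi\operatorname{ind}Z_{\perp,i}/2}}{|\det Z_{\perp,i}|^{1/2}} .$$

Multiply these factors by (16) and by $\prod_i\sqrt{\rho(x_i)}$, and use (13). Together with $e^{ik\ell_C}$, the result is exactly $\mathcal A_C(k)$.

This value does not depend on $q_1$. The remaining integration over $q_1$ slides all the cutoffs along the chain, with the action as measure. The errors are symbols of relative order $-\varepsilon$. Summing over the operators $B$, and over the points of the chain at which they are met, proves (15).

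### 4.4 The sum over closed trajectories

Insert (15) in (14). Since $\chi_1(z(s'))\chi_1(z(s'+\delta))=0$, the weights add up to

$$\int_0^{\ell_C^\#}\big[1-\chi_1(z(s'))\,\chi_1(z(s'+\delta))\big]ds'=\ell_C^\# .$$

Finally,

$$\sum_nf(k_n-k)=\frac1{2\pi}\int\hat f(s)\,e^{iks}\operatorname{Tr}U(s)\,ds .$$

Smooth terms contribute $O(k^{-\infty})$. A term $\frac1{2\pi}\int e^{-ik'(s-\ell)}\sigma(k')\,dk'$, with $\sigma$ a symbol, contributes $\frac1{2\pi}\hat f(\ell)\,e^{ik\ell}\sigma(k)$, up to one order lower in $k$. This proves (6). ∎

### 4.5 Examples

*One dimension.* Here $\alpha=\frac12$, $\nu_\gamma=0$ and $D_\gamma=1/|a_+a_-|$. Formula (4) reduces to $e^{ik\ell_C}$ times a factor $1/\sqrt2$ for each transmission and $-i/\sqrt2$ for each reflection. These are the familiar barrier-top coefficients, in agreement with [9].

*Two pendula.* On the flat torus $(\mathbb R/2\pi\mathbb Z)^2$ take

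$$V=-\lambda_1^2(1-\cos x_1)-\lambda_2^2(1-\cos x_2),\qquad \lambda_1<\lambda_2 .$$

On a closed trajectory, either one pendulum rotates above its separatrix or both have zero energy. In the first case the action exceeds $8\lambda_1$. Hence the least action, $8\lambda_1$, is attained only by

$$\gamma(t)=(4\arctan e^{\lambda_1t},\,0)$$

and by its time reverse. For this orbit

$$c=-32\lambda_1,\qquad \nu_\gamma=0,\qquad Y_\pm=\operatorname{diag}\big(\dot\gamma_1/4\lambda_1,\;e^{\mp\lambda_2t}\big),\qquad D_\gamma=\frac{\lambda_2}{8\lambda_1^2}.$$

For $\hat f$ supported close to $8\lambda_1$, and with $\beta=\lambda_2/2\lambda_1$,

$$\sum_nf(k_n-k)=\frac{8\lambda_1}{\pi}\,\frac{\Gamma(\frac12+\beta)}{\sqrt{2\pi}}\,(-32i\lambda_1k)^{-\beta}\,e^{8i\lambda_1k}\big[\hat f(8\lambda_1)+O(k^{-\varepsilon})\big].$$

*Reading the exponents from the spectrum.* On any $M$, suppose that the only closed trajectories of action $\ell$ are a nondegenerate one-link chain and its reverse. Time reversal exchanges $v^+$ with $v^-$ and preserves $D_\gamma$ and $\nu_\gamma$. The two amplitudes are therefore equal and cannot cancel.

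If $\hat f$ is supported near $\ell$ and $\hat f(\ell)\ne0$, the sum in (6) has modulus asymptotic to a positive multiple of $k^{-\beta}$. The scaled spectrum thus determines $(\lambda_2+\dots+\lambda_d)/\lambda_1$. On a surface it determines $\lambda_2/\lambda_1$.

## 5. Conclusions

The structure found in [2] for periodic orbits extends to stationary points of infinite period. A connecting orbit has a Morse phase and a determinant computed from Jacobi fields, just as a periodic orbit does. The new ingredient is the integration over the time spent at each summit. It is not Gaussian, and it lets the instability exponents into the power of $\hbar$.

The theorem concerns the maximum of a scalar potential, at exactly the critical energy, and gives the leading term of each chain. Saddle points, vector potentials, degenerate chains and uniformity in the energy are not treated.

## Appendix. Proof of Lemma 1

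The argument treats a boundary value problem of Shilnikov's type [18]. Until the last step, all estimates include derivatives in $x$ and $\eta$.

**The approach to the summit.** The field $-X$ has linear part $-\operatorname{diag}(\lambda_j)$. For small initial data, its solutions and their derivatives in the data are $O(e^{-\lambda't})$, with $\lambda'$ as close to $\lambda$ as desired. The nonlinear terms are therefore $O(e^{-2\lambda't})$. Variation of constants gives

$$e^{-tX}x=e^{-\lambda t}\big[v(x)+O(e^{-\varepsilon t})\big].$$

The identity $Xv=\lambda v$ follows from the definition of $v$. The linear part of $v$ is the projection on the slowest eigenspace.

**The boundary value problem.** Let $z_+(t)$ be the stable orbit with initial position $y(\eta)$. Let $z_-(t)$ be the unstable orbit with position $x$ at time $T$. Then

$$z_+=O(e^{-\lambda t}),\qquad z_-=O(e^{-\lambda(T-t)}).$$

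Seek the solution in the form $z=z_++z_-+\zeta$.

The nonlinear part $N$ of the vector field vanishes to second order, so

$$N(z_++z_-)-N(z_+)-N(z_-)=O(|z_+||z_-|)=O(\tau).$$

The mismatch in the boundary conditions is also $O(\tau)$.

Consider the linear system $\dot x_j=p_j+F_j$, $\dot p_j=\lambda_j^2x_j+G_j$, with $p(0)$ and $x(T)$ prescribed. Its solution is bounded in the supremum norm by a constant times the data, uniformly in $T\ge0$. This is read off from the Neumann–Dirichlet Green function of $-\partial_t^2+\lambda_j^2$.

In a small ball, the contraction principle therefore gives existence, uniqueness and $\zeta=O(\tau)$. Differentiating the equation for $\zeta$ gives, inductively, the same invertible linear problem with right-hand sides $O(\tau)$. The derivatives of $\zeta$ obey the same bound.

**The phase.** At $t=T/2$ the position and momentum are

$$\tau^{1/2}\big[v(x)+v(y)\big],\qquad \lambda\tau^{1/2}\big[v(x)-v(y)\big],$$

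with errors $O(\tau^{1/2+\varepsilon})$. Hence

$$\partial_T\Phi=-H=2\lambda^2\tau\,v(x)\cdot v(y)+O(\tau^{1+\varepsilon}).$$

As $T\to\infty$ one has $\partial_x\Phi\to d\varphi(x)$ and $\partial_\eta\Phi\to y(\eta)$. Also $\Phi(T,0,0)=0$. These relations identify the limit of $\Phi$, and integration from $T$ to infinity proves (7).

**The amplitudes.** Along the solution just constructed,

$$\log a_0=-\frac12\int_0^T\Delta\Phi(t,x(t),\eta)\,dt .$$

Split the integral at $T/2$.

On the first half, $x(t)=e^{-tX}y+O(\tau^{1/2})$. Up to $O(\tau^{1/2})$, the integrand is $2\Lambda$ plus a function of $(t,\eta)$ which is $O(e^{-\lambda t})$.

On the second half, $x(t)=e^{-(T-t)X}x+O(\tau^{1/2})$, and $\Delta\Phi=\Delta\varphi+O(\tau^{1/2})$.

Adding the two halves gives

$$\log a_0=-\Lambda T+\log\tilde h(\eta)+\log h(x)+O\big((1+T)\tau^{1/2}\big).$$

The quotients $b_j=a_j/a_0$ satisfy

$$(\partial_T+\nabla\Phi\cdot\nabla)b_j=\tfrac i2\,a_0^{-1}\Delta(a_0b_{j-1}).$$

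The derivatives of $\log a_0$ and of $x(t)$ are bounded. Integration along the solution therefore gives $b_j=O((1+T)^j)$ by induction.

**Time derivatives.** Put $Q=\Phi-\varphi(x)-\varphi(y)-y\cdot\eta$. The Hamilton–Jacobi equation reads

$$(\partial_T+X)Q=-\tfrac12|\nabla Q|^2 .$$

The operator $\partial_T+X$ annihilates $\tau\,v(x)\cdot v(y)$. Similarly, $\partial_T+X+\frac12\Delta\varphi$ annihilates $\tau^\alpha h(x)$.

The Hamilton–Jacobi and transport equations thus express each $T$-derivative of a remainder through spatial derivatives already estimated. This completes the proof. ∎
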